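\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{innercustomtheorem}{Theorem}
\newenvironment{customtheorem}[1]
  {\renewcommand\theinnercustomtheorem{#1}\innercustomtheorem}
  {\endinnercustomtheorem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ee}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\title[Parallel repetition with quantum messages]{Parallel repetition for two-player games with quantum messages}
\author{Claude}
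\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two-player one-round games in which the questions and answers are quantum states and the players share arbitrary finite-dimensional entanglement. We prove that, for every such game of value $1-\delta<1$, the probability of winning $k$ parallel copies decays exponentially in $k$, and we prove the corresponding threshold theorem. For messages of length $\ell$, the rate of decay is at least $\ell^{-3}\exp(-O(\delta^{-1/2}\log(2/\delta)))$. We also construct games with $\ell=O(\log(1/\delta))$ whose rate is at most $\exp(-\Omega(\delta^{-1/2}))$. Thus the polynomial dependence on $\delta$ that holds for classical messages is false for quantum messages. Both results come from the link between embezzlement, Cuntz isometries and modular eigenoperators. We use this link to show that a register of small conditional mutual information can be moved from one player to the other with no communication, with an error that does not depend on any dimension.
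\end{abstract}

\maketitle

\section{Introduction}

In a two-player quantum game, a referee exchanges one round of quantum messages with two players (Alice and Bob), who may share entanglement but may not communicate. The game $G$ is given by finite-dimensional Hilbert spaces $R,A,B,A',B'$, a unit vector $\eta \in R \otimes A \otimes B$, and an operator $0 \leq W \leq I$ on $R \otimes A' \otimes B'$. The referee prepares $\eta$, keeps $R$, and sends $A$ to Alice and $B$ to Bob. The players share a unit vector $\psi \in E \otimes F$, apply isometries $U:A \otimes E \to A' \otimes E'$ and $V:B \otimes F \to B' \otimes F'$, and return $A'$ and $B'$. The referee measures $\{W,I-W\}$, and the players win on the first outcome. The value of the game is
\begin{equation}
\omega(G)=\sup \big\| W^{1/2}(U \otimes V)(\eta \otimes \psi) \big\|^2, \label{equation: value}
\end{equation}
where the supremum is over $\psi,U,V$ and all finite-dimensional $E,F,E',F'$. Nonlocal games with classical messages are the case where $\eta=\sum_{x,y} \sqrt{\pi(x,y)}\, e_{xy} \otimes e_x \otimes e_y$ and $W$ is diagonal. Other examples are the coherent state exchange game \cite{LTW13}, semi-quantum games \cite{Bu12}, quantum XOR games \cite{RV15} and rank-one quantum games \cite{CJPP15}.

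In the $k$-fold parallel repetition, the referee runs $k$ independent copies of $G$ at once, and each player may act jointly on all of their questions. We write $\omega_k(G,\tau)$ for the supremum of the probability of winning at least $\tau k$ copies. The parallel repetition problem asks whether $\omega(G)<1$ forces $\omega_k(G,1)$ to decay exponentially, and at what rate.

For classical players, this is Raz's theorem \cite{Raz98}, which was simplified by Holenstein \cite{Ho09} and extended to thresholds by Rao \cite{Rao11}. The rate is polynomial in the gap $\delta$ between the value and the threshold. For entangled players and classical messages, exponential decay was proved for XOR games \cite{CSUU08}, product distributions \cite{JPY14}, projection games \cite{DSV15} and anchored games \cite{BVY22}, while Yuen obtained polynomial decay in general \cite{Yu16}. That case is now settled: a recent preprint of OpenAI \cite{OAI26} proves a threshold theorem for all games with classical messages, at a rate proportional to $\delta^5$ divided by the answer length. Much less is known once the messages are quantum. Chung, Wu and Yuen \cite{CWY15} allow quantum answers when the questions are classical and independent. Cooney, Junge, Palazuelos and P\'erez-Garc\'ia \cite{CJPP15} show that the value of a rank-one game is not multiplicative, although its value with one-way communication is. For a general quantum game with $\omega(G)<1$, we know of no earlier proof even that $\omega_k(G,1) \to 0$.

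In this paper we solve the problem for all two-player quantum games. We define the \textbf{message length} of $G$ to be $\ell=1+\log\dim(A \otimes B \otimes A' \otimes B')$.

\begin{customtheorem}{\ref{theorem: repetition}}
There is an absolute constant $c>0$ with the following property. Let $G$ be a quantum game of message length $\ell$, let $\omega(G)<\tau \leq 1$, and set $\beta=\sqrt{1-\omega(G)}-\sqrt{1-\tau}$. Then for every $k \geq 1$,
\[ \omega_k(G,\tau) \leq \exp\left(-\frac{(\beta/2)^{c/\beta}}{\ell^3}\, k\right). \]
\end{customtheorem}

If $\tau=\omega(G)+\delta$, then $\beta \geq \delta/2$, and if moreover $\tau=1$, then $\beta=\sqrt{\delta}$. In particular, for a two-prover one-round quantum proof system with a constant gap, polynomially many parallel repetitions make the error exponentially small. For classical messages, the rate in \cite{OAI26} is far better than ours. For quantum messages, no such rate is possible.

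\begin{customtheorem}{\ref{theorem: counterexample}}
For each $m \geq 4$, there is a quantum game $G_m$, all of whose messages have dimension at most $8m$, such that
\[ \omega(G_m) \leq 1-\frac{1}{(300m)^2} \quad \text{and} \quad \liminf_{k \to \infty} \omega_k(G_m,1)^{1/k} \geq \exp\big(-e^{-m/2}\big). \]
\end{customtheorem}

With $\delta=(300m)^{-2}$, the rate for $G_m$ is at most $\exp(-\delta^{-1/2}/600)$. Hence, every bound of the form $\omega_k(G,1) \leq \exp(-\Omega(\delta^a k/\ell^b))$ fails for quantum games. Moreover, the exponent $\delta^{-1/2}\log(2/\delta)$ that Theorem \ref{theorem: repetition} gives for $\tau=1$ is optimal apart from the logarithm.

Our starting point is Harris's analysis of exact embezzlement \cite{Ha26}. He uses the equality case of the Cauchy--Schwarz inequality to show that, after a compression, the first block column of each player consists of adjoints of Cuntz isometries. These are eigenoperators for the modular group of the catalyst, and a condition on one player's marginal suffices to recover the other player's operators. For a maximally entangled target of rank $d$, the two columns $(R_j)$ and $(T_j)$ satisfy
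\begin{equation}
\sum_j R_j^*R_j=I, \qquad \sum_j R_jR_j^*=dI, \qquad \sum_j \la R_jT_j\psi,\psi \ra=\sqrt{d}, \label{equation: Harris}
\end{equation}
and the imbalance $d$ between the first two sums is the modular eigenvalue. Our observation is that the act of sending a register is also described by an unbalanced column. We split this column into modular eigenoperators, and cancel the imbalance of each piece against an embezzling column. The result is the following, where $I(R:M|A)$ is the conditional mutual information.

\begin{customtheorem}{\ref{theorem: transfer}}
There is an absolute constant $c_1>0$ with the following property. Let $0<\beta \leq 1$, and let $\eta \in R \otimes A \otimes M \otimes B$ be a unit vector with $I(R:M|A) \leq (\beta/2)^{c_1/\beta}$. If Alice holds $A \otimes M$ and Bob holds $B$, then they can move $M$ to Bob with error $\beta$, using only local isometries and shared entanglement.
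\end{customtheorem}

States of small conditional mutual information are approximately recoverable \cite{FR15}, but they need not be close to Markov chains (see \cite{ILW08,FR15}), so Theorem \ref{theorem: transfer} does not reduce to the exact case. Theorem \ref{theorem: counterexample} uses modular theory in the opposite direction. A catalyst cannot change a relative modular spectrum, and entropies are almost blind to the fine structure of that spectrum.

We need approximate, finite-dimensional forms of the ideas in \cite{Ha26}, so we do not invoke its theorems directly. Several other ingredients have earlier sources. Absorbing weights into a catalyst is the method of Haagerup and Musat \cite{HM08} and of Regev and Vidick \cite{RV14} for the operator space Grothendieck inequality, where Pisier and Shlyakhtenko \cite{PS02} had used Fock space. Embezzlement was first applied to parallel repetition in \cite{DSV15}. We condition on winning a few copies as in \cite{Raz98,Rao11}, and we divide the referee's other registers between the players as in Touchette's work on information complexity \cite{To15}. We leave open whether $\ell^3$ can be replaced by a function of the answer length alone, and we do not treat commuting operator strategies.

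The paper has four further sections. Section \ref{section: embezzlement} constructs the embezzling columns and turns balanced families of operators into local isometries. Section \ref{section: transfer} proves Theorem \ref{theorem: transfer}, and deduces that conditions on each player's marginal are enough for a bipartite conversion. Section \ref{section: repetition} verifies these conditions for a repeated game, and Section \ref{section: gap} constructs the games $G_m$.

\section{Embezzlement and balanced families}
\label{section: embezzlement}

This section contains the two tools that produce local strategies. We begin with conventions for the whole paper. Hilbert spaces are finite-dimensional, except for one use of Fock space, and we write $RA$ for $R \otimes A$. Inner products are linear in the first variable. We omit identity operators, identity channels and flips of tensor factors. A \textbf{channel} is a completely positive, trace preserving map. The marginal of a vector or density matrix $\eta$ on a register $X$ is $\eta_X$. Logarithms are natural, $H$ is the von Neumann entropy, $H(R|A)=H(RA)-H(A)$, and $I(R:M|A)=H(R|A)-H(R|AM)$. We refer to \cite{Wa18} for standard facts such as Uhlmann's theorem.

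\begin{definition}
\label{definition: conversion}
Let $\xi \in RA_0B_0$ and $\zeta \in RA_1B_1$ be unit vectors. We say that $\xi$ \textbf{converts to $\zeta$ with error $\beta$} if there are unit vectors $\psi \in EF$ and $\psi' \in E'F'$, and isometries $U:A_0E \to A_1E'$ and $V:B_0F \to B_1F'$, such that
\[ \|(U \otimes V)(\xi \otimes \psi)-\zeta \otimes \psi'\| \leq \beta. \]
To \textbf{move $M$ to Bob} in $\eta \in RAMB$ is to convert $\eta \in R(AM)B$ to $\eta \in RA(MB)$.
\end{definition}

Conversions can be composed, and their errors add. For operators $K_j:A_0 \to A_1$ and $L_j:B_0 \to B_1$, the Cauchy--Schwarz inequality gives
\begin{equation}
\Big\|\sum_j K_j \otimes L_j\Big\|^2 \leq \min\Big\{ \Big\|\sum_j K_j^*K_j\Big\| \Big\|\sum_j L_jL_j^*\Big\|, \ \Big\|\sum_j K_jK_j^*\Big\| \Big\|\sum_j L_j^*L_j\Big\| \Big\}. \label{equation: CS}
\end{equation}

\begin{definition}
A finite family of operators $K_j:A_0 \to A_1$ is \textbf{balanced} if $\sum_j K_j^*K_j \leq I$ and $\sum_j K_jK_j^* \leq I$.
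\end{definition}

The first tool is a finite-dimensional substitute for the operators $d^{-1/4}R_j$ of (\ref{equation: Harris}), with $d$ replaced by an arbitrary $e^{\lambda}>0$. The construction is from \cite{RV14}, and we give the short proof. It uses the van Dam--Hayden states \cite{vDH03}
\[ \psi_N=h_N^{-1/2}\sum_{p=1}^N p^{-1/2} e_p \otimes e_p, \qquad h_N=\sum_{p=1}^N \frac{1}{p}. \]

\begin{lemma}
\label{lemma: columns}
There are matrices $Z_{pq}^{\lambda} \in M_N$, for $1 \leq p,q \leq N$, depending continuously on $\lambda \in \bR$, such that
\[ \sum_{p,q} (Z_{pq}^{\lambda})^*Z_{pq}^{\lambda} \leq e^{-\lambda/2}I \quad \text{and} \quad \sum_{p,q} Z_{pq}^{\lambda}(Z_{pq}^{\lambda})^* \leq e^{\lambda/2}I. \]
Moreover, $r_N(\lambda)=\sum_{p,q} \la (Z_{pq}^{\lambda} \otimes Z_{pq}^{\lambda})\psi_N,\psi_N \ra$ lies in $[0,1]$ and tends to $1$ as $N \to \infty$, for each $\lambda$.
\end{lemma}

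\begin{proof}
Put $t=e^{\lambda}$. Let $w_{pq}$ be the length of $[t(p-1),tp) \cap [q-1,q)$, and set $Z_{pq}^{\lambda}=t^{-1/4}w_{pq}^{1/2}e_pe_q^*$. The two inequalities follow from $\sum_p w_{pq} \leq 1$ and $\sum_q w_{pq} \leq t$, and then $r_N(\lambda) \leq 1$ by (\ref{equation: CS}). Every $u$ in the intersection above satisfies $\sqrt{tpq} \leq u+1+t$. Therefore,
\[ r_N(\lambda)=\frac{1}{h_N}\sum_{p,q} \frac{w_{pq}}{\sqrt{tpq}} \geq \frac{1}{h_N}\int_0^{N\min\{1,t\}} \frac{du}{u+1+t}, \]
and the right side tends to $1$.
\end{proof}

The second tool replaces a balanced family by a single operator. It is Grothendieck's rounding by signs, with Gaussians replaced by the real parts of Cuntz--Toeplitz isometries.

\begin{proposition}
\label{proposition: rounding}
There is an absolute constant $c_0$ with the following property. Let $\xi \in RA_0B_0$ and $\zeta \in RA_1B_1$ be unit vectors, and let $0<\ee \leq 1$. Suppose that $(K_j)$ and $(L_j)$ are balanced families with
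\[ \re \sum_j \la (K_j \otimes L_j)\xi,\zeta \ra \geq 1-\ee. \]
Then $\xi$ converts to $\zeta$ with error $\sqrt{c_0\ee\log(2/\ee)}$.
\end{proposition}

\begin{proof}
Regard $K_j$ and $L_j$ as off-diagonal operators on $A_0 \oplus A_1$ and $B_0 \oplus B_1$. For each $j$, form the two self-adjoint pairs
\[ (X,Y)=\Big(\frac{K_j+K_j^*}{\sqrt{2}},\frac{L_j+L_j^*}{\sqrt{2}}\Big) \quad \text{and} \quad (X,Y)=\Big(\frac{i(K_j-K_j^*)}{\sqrt{2}},\frac{-i(L_j-L_j^*)}{\sqrt{2}}\Big). \]
Since the families are balanced, $\sum X^2 \leq I$ and $\sum Y^2 \leq I$. Adjoin the pairs $((I-\sum X^2)^{1/2},0)$ and $(0,(I-\sum Y^2)^{1/2})$. We obtain self-adjoint pairs $(X_a,Y_a)$, $1 \leq a \leq d$, with $\sum_a X_a^2=I$ and $\sum_a Y_a^2=I$, for which
\[ \Phi:=\sum_a X_a \otimes Y_a=\sum_j (K_j \otimes L_j+K_j^* \otimes L_j^*) \]
is a self-adjoint contraction. Set $\chi=(\xi+\zeta)/\sqrt{2}$. Odd powers of $\Phi$ map each of $A_0B_0$ and $A_1B_1$ into the other. Since $1-x^r \leq r(1-x)$ on $[-1,1]$, for odd $r$ we have
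\begin{equation}
\re \la \Phi^r\xi,\zeta \ra=\la \Phi^r\chi,\chi \ra \geq 1-\min\{2,r\ee\}. \label{equation: powers}
\end{equation}

Let $S_1,\dots,S_d$ be the left creation operators on the full Fock space over $\bC^d$, which has an orthonormal basis $(e_{\mu})$ indexed by finite words. Put $s_a=S_a+S_a^*$. For a word $\mu=\mu_1 \cdots \mu_r$, write $X_{\mu}=X_{\mu_1} \cdots X_{\mu_r}$, and similarly for other families. As $S_a^*S_b=\delta_{ab}I$, the operator $T=\sum_a X_a \otimes S_a$ is an isometry, and $T^*$ annihilates every vector $h \otimes e_{\emptyset}$. Define polynomials by $P_0=1$, $P_1=x$ and $P_{r+1}=xP_r-P_{r-1}$. They form an orthonormal basis for $L^2$ of the semicircle law on $[-2,2]$. By induction, $P_r(T+T^*)(h \otimes e_{\emptyset})=T^r(h \otimes e_{\emptyset})$. Hence, for a real polynomial $f=\sum_r f_rP_r$,
\begin{equation}
f\Big(\sum_a X_a \otimes s_a\Big)(h \otimes e_{\emptyset})=\sum_{\mu} f_{|\mu|}\, X_{\mu}h \otimes e_{\mu}. \label{equation: Fock}
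\end{equation}
The same formula holds for the $Y_a$.

By Voiculescu's theorem on independent Gaussian matrices \cite{Vo91} (see also \cite[Chapter 5]{AGZ10}), for large $n$ we may choose self-adjoint $g_1,\dots,g_d \in M_n$ of norm at most $3$ so that $\frac{1}{n}\Tr(g_{\nu'}^*g_{\nu}) \to \la s_{\nu}e_{\emptyset},s_{\nu'}e_{\emptyset} \ra$ for all words $\nu,\nu'$. If $\varphi_n=n^{-1/2}\sum_p e_p \otimes e_p$, this says that
\[ \la (g_{\nu} \otimes \overline{g_{\nu'}})\varphi_n,\varphi_n \ra \longrightarrow \sum_{\mu} \la s_{\nu}e_{\emptyset},e_{\mu} \ra \la s_{\nu'}e_{\emptyset},e_{\mu} \ra, \]
since the inner products on the right are real. Put $U_n=f(\sum_a X_a \otimes g_a)$ and $V_n=f(\sum_a Y_a \otimes \overline{g_a})$. Expanding in words and using (\ref{equation: Fock}), we get
\begin{equation}
\la (U_n \otimes V_n)(\xi \otimes \varphi_n),\zeta \otimes \varphi_n \ra \longrightarrow \sum_{\mu} f_{|\mu|}^2 \la (X_{\mu} \otimes Y_{\mu})\xi,\zeta \ra=\sum_r f_r^2 \la \Phi^r\xi,\zeta \ra. \label{equation: limit}
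\end{equation}

If $|f| \leq 1$ on $[-3d,3d]$, then $U_n$ and $V_n$ are contractions. Polynomials with this bound approximate the sign function in $L^2$ of the semicircle law. The coefficients of the sign function are
\[ \sigma_r=\frac{2}{\pi}\int_0^{\pi} \sgn(\cos u)\sin(u)\sin((r+1)u)\,du. \]
They vanish for even $r$, and $\sum_r \sigma_r^2=1$. Also $|\sigma_r| \leq 3/(r+1)$, by integration by parts, because $\sgn(\cos u)\sin(u)$ vanishes at the endpoints and has total variation $4$. Thus, $\sum_r \sigma_r^2\min\{2,r\ee\}<\frac{1}{2}c_0\ee\log(2/\ee)$ for an absolute constant $c_0$. By (\ref{equation: powers}), we can choose $f$ and then $n$ so that the left side of (\ref{equation: limit}) has real part at least $1-\frac{1}{2}c_0\ee\log(2/\ee)$.

That inner product involves only the corners $A_0\bC^n \to A_1\bC^n$ of $U_n$ and $B_0\bC^n \to B_1\bC^n$ of $V_n$. Dilate these contractions to isometries into $A_1E'$ and $B_1F'$, where $E'$ and $F'$ contain $\bC^n$. The inner product is unchanged and both vectors now have norm one, which gives the stated error.
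\end{proof}

\section{Moving a register without communication}
\label{section: transfer}

We now apply these tools to a unit vector $\eta \in RAMB$, where Alice holds $AM$. Complex powers of a positive matrix are taken on its support and are zero on its kernel. Fix an orthonormal basis $(e_j)$ of $M$. For $z \in \bC$, define
\[ K_j(z)=\eta_A^{-z}(I_A \otimes e_j^*)\eta_{AM}^z:AM \to A, \qquad L_j(z)=\eta_{MB}^z(e_j \otimes I_B)\eta_B^{-z}:B \to MB, \]
and consider the entire function
\[ \phi(z)=\sum_j \la (K_j(z) \otimes L_j(z))\eta,\eta \ra=\la (\eta_A^{-z} \otimes \eta_{MB}^z)(\eta_{AM}^z \otimes \eta_B^{-z})\eta,\eta \ra. \]
At $z=0$, these operators describe Alice handing $M$ to Bob, and imaginary $z$ rotates them by the modular groups of the four marginals. The contraction that appears at $z=1/2$ was found by Lin, Kim and Hsieh \cite{LKH23}, and differentiating such a family at the boundary is an idea from \cite{Wil15}.

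\begin{lemma}
\label{lemma: strip}
Let $\kappa=I(R:M|A)$. Then the following hold:
\begin{enumerate}
\item If $\re z=0$, then $\sum_j K_j(z)^*K_j(z) \leq I$ and $\sum_j L_j(z)L_j(z)^* \leq I$.
\item If $\re z=\frac{1}{2}$, then $\sum_j K_j(z)K_j(z)^* \leq I$ and $\sum_j L_j(z)^*L_j(z) \leq I$.
\item For $\theta \in \bR$, we have $1-\re\phi(\frac{1}{4}+i\theta) \leq \min\{2,\kappa e^{2\pi|\theta|}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because imaginary powers are contractions and $\sum_j e_je_j^*=I_M$. For (2), the two sums are $\eta_A^{-z}\Tr_M(\eta_{AM})\eta_A^{-\bar{z}}$ and $\eta_B^{-\bar{z}}\Tr_M(\eta_{MB})\eta_B^{-z}$, which are the support projections of $\eta_A$ and $\eta_B$.

The function $\phi$ is bounded on the strip $0 \leq \re z \leq \frac{1}{2}$. By (1), (2), (\ref{equation: CS}) and the three lines theorem, $|\phi| \leq 1$ there. The support projection of each marginal fixes $\eta$, so $\phi(0)=1$ and
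\[ \phi'(0)=H(A)-H(MB)-H(AM)+H(B)=-\kappa. \]
Here we used $H(MB)=H(RA)$ and $H(B)=H(RAM)$. The map $w=\tan(\pi z)$ takes the open strip conformally onto the right half-plane. In this coordinate, $u=1-\re\phi$ is a non-negative harmonic function, and $u(x)/x \to \kappa/\pi$ as $x \downarrow 0$. Harnack's inequality gives
\[ u(w) \leq u(x)\frac{|w+x|+|w-x|}{|w+x|-|w-x|}=\frac{u(x)}{x} \cdot \frac{(|w+x|+|w-x|)^2}{4\re w} \]
for $x>0$. Letting $x \downarrow 0$ yields $u(w) \leq \kappa|w|^2/(\pi\re w)$. When $z=\frac{1}{4}+i\theta$, we have $|w|=1$ and $\re w=1/\cosh(2\pi\theta)$, so (3) follows.
\end{proof}

A pair of balanced families must satisfy four inequalities, and each edge of the strip supplies two of them. The next proof brings all four to the middle line, at the price of weights that the catalyst then absorbs.

\begin{theorem}
\label{theorem: transfer}
There is an absolute constant $c_1>0$ with the following property. Let $0<\beta \leq 1$, and let $\eta \in R \otimes A \otimes M \otimes B$ be a unit vector with $I(R:M|A) \leq (\beta/2)^{c_1/\beta}$. If Alice holds $A \otimes M$ and Bob holds $B$, then they can move $M$ to Bob with error $\beta$, using only local isometries and shared entanglement.
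\end{theorem}

\begin{proof}
Let $\ee=c'\beta^2/\log(2/\beta)$, where the absolute constant $c'>0$ is small enough that $\ee \leq 1$ and $c_0\ee\log(2/\ee) \leq \beta^2$ for all $\beta \in (0,1]$. Let $\theta$ be a centered Gaussian random variable of variance $1/(4\ee)$, and put
\[ \Theta=\sqrt{\frac{\log(16/\ee)}{2\ee}}=O\Big(\frac{\log(2/\beta)}{\beta}\Big). \]
Then $\Pr(|\theta|>\Theta) \leq 2e^{-2\ee\Theta^2}=\ee/8$. If $c_1$ is large enough, then $I(R:M|A)e^{2\pi\Theta} \leq \ee/4$, and part (3) of Lemma \ref{lemma: strip} gives
\begin{equation}
\re \bE\,\phi(\tfrac{1}{4}+i\theta) \geq 1-\ee/2. \label{equation: average}
\end{equation}

Using the spectral projections of the marginals, we decompose into modular eigenoperators:
\[ K_j(\tfrac{1}{4}+z)=\sum_x e^{zx}K_{j,x} \quad \text{and} \quad L_j(\tfrac{1}{4}+z)=\sum_y e^{-zy}L_{j,y}, \]
where $x$ and $y$ run over finite subsets of $\bR$. Let $g$ be the square root of the centered Gaussian density of variance $\ee$. Completing the square shows that, for real $a,x,y$,
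\begin{equation}
\int_{\bR} e^{a\lambda}g(\lambda-x)g(\lambda-y)\,d\lambda=e^{a^2\ee/2}\,e^{a(x+y)/2}\,\bE\, e^{i\theta(x-y)}. \label{equation: Gaussian}
\end{equation}
Define $K_j^{\lambda}=\sum_x g(\lambda-x)K_{j,x}$ and $L_j^{\lambda}=\sum_y g(\lambda-y)L_{j,y}$. The case $a=0$ of (\ref{equation: Gaussian}) gives
\begin{equation}
\int_{\bR} \sum_j \la (K_j^{\lambda} \otimes L_j^{\lambda})\eta,\eta \ra\,d\lambda=\bE\,\phi(\tfrac{1}{4}+i\theta). \label{equation: overlap}
\end{equation}
For general $a$, it gives
\[ \int_{\bR} e^{a\lambda}(K_j^{\lambda})^*K_j^{\lambda}\,d\lambda=e^{a^2\ee/2}\,\bE\,K_j(\tfrac{1}{4}+\tfrac{a}{2}+i\theta)^*K_j(\tfrac{1}{4}+\tfrac{a}{2}+i\theta). \]
The same identity holds with the adjoint on the second factor, and both hold for $L$ with the argument $\frac{1}{4}-\frac{a}{2}-i\theta$. Taking $a=\pm\frac{1}{2}$ and applying parts (1) and (2) of Lemma \ref{lemma: strip}, we find that
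\begin{equation}
\int_{\bR} e^{-\lambda/2}\sum_j (K_j^{\lambda})^*K_j^{\lambda}\,d\lambda \leq e^{\ee/8}I, \qquad \int_{\bR} e^{\lambda/2}\sum_j K_j^{\lambda}(K_j^{\lambda})^*\,d\lambda \leq e^{\ee/8}I, \label{equation: weighted}
\end{equation}
and that the same two inequalities hold for $L_j^{\lambda}$.

Now take the matrices of Lemma \ref{lemma: columns}, and form the families
\[ \widehat{K}=e^{-\ee/16}K_j^{\lambda} \otimes Z_{pq}^{\lambda} \quad \text{and} \quad \widehat{L}=e^{-\ee/16}L_j^{\lambda} \otimes Z_{pq}^{\lambda}, \]
indexed by $(\lambda,j,p,q)$. By (\ref{equation: weighted}) and Lemma \ref{lemma: columns}, both are balanced, if sums over $\lambda$ are read as integrals. Moreover,
\[ \int_{\bR}\sum_{j,p,q} \la (\widehat{K} \otimes \widehat{L})(\eta \otimes \psi_N),\eta \otimes \psi_N \ra\,d\lambda=e^{-\ee/8}\int_{\bR} r_N(\lambda)\sum_j \la (K_j^{\lambda} \otimes L_j^{\lambda})\eta,\eta \ra\,d\lambda. \]
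By dominated convergence, (\ref{equation: overlap}) and (\ref{equation: average}), the real part of this quantity exceeds $1-\ee$ for large $N$. The real and imaginary parts of the matrix entries of $\widehat{K}$ and $\widehat{L}$ span a finite-dimensional space of real $L^2$ functions of the index. Expanding in an orthonormal basis of this space replaces the two families by finite ones, and changes none of the quadratic expressions above. By Proposition \ref{proposition: rounding}, the players can move $M$ to Bob in $\eta \otimes \psi_N$ with error $\beta$. Counting $\psi_N$ as part of their shared entanglement finishes the proof.
\end{proof}

In \cite{Ha26}, a bipartite embezzlement protocol is recovered from a monopartite one. The next corollary is an analogue for arbitrary conversions. It is enough for each player to be able to reproduce their own marginal with $R$.

\begin{corollary}
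\label{corollary: monopartite to bipartite}
There is an absolute constant $c_2>0$ with the following property. Let $\eta \in RAB$ and $\Psi \in RPQ$ be unit vectors, let $\ell \geq \max\{1,\log\dim R\}$, and let $0<\beta \leq 1$. Suppose that $\Lambda$ is a channel from $A$ to $P$ and $\Lambda'$ is a channel from $B$ to $Q$, with
\[ \|\Psi_{RP}-\Lambda(\eta_{RA})\|_1 \leq \ee \quad \text{and} \quad \|\Psi_{RQ}-\Lambda'(\eta_{RB})\|_1 \leq \ee. \]
If $\ee\ell \leq (\beta/2)^{c_2/\beta}$, then $\eta$ converts to $\Psi$ with error $\beta$.
\end{corollary}

\begin{proof}
By the Alicki--Fannes--Winter inequality \cite{Wi16}, if two states on $RX$ are within $\ee \leq 1$ in trace norm, then their values of $H(R|X)$ differ by at most $2\ee\log\dim R+2\sqrt{\ee}$. Since $\ee\ell \leq 1$, this is at most $\nu:=4\sqrt{\ee\ell}$. Purity gives $H(R|P)_{\Psi}=-H(R|Q)_{\Psi}$ and $H(R|A)_{\eta}=-H(R|B)_{\eta}$. Using data processing in the third step, we obtain
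\begin{align*}
H(R|P)_{\Lambda(\eta_{RA})} &\leq -H(R|Q)_{\Psi}+\nu \\
&\leq -H(R|Q)_{\Lambda'(\eta_{RB})}+2\nu \\
&\leq -H(R|B)_{\eta}+2\nu=H(R|A)_{\eta}+2\nu.
\end{align*}
Let Alice apply a Stinespring isometry $A \to PM$ for $\Lambda$, and call the resulting vector $\eta' \in RPMB$. The last display says that $I(R:M|P)_{\eta'} \leq 2\nu$. If $c_2$ is large enough, then $2\nu \leq (\beta/4)^{2c_1/\beta}$ and $\sqrt{\ee} \leq \beta/2$. By Theorem \ref{theorem: transfer}, the players can move $M$ to Bob with error $\beta/2$. Finally, $\|\eta'_{RP}-\Psi_{RP}\|_1 \leq \ee$. By Uhlmann's theorem, some isometry $MB \to QF'$ takes $\eta'$ to within $\sqrt{\ee}$ of the tensor product of $\Psi$ with a unit vector of $F'$.
\end{proof}

\section{Parallel repetition}
\label{section: repetition}

Here we show that conditioning a repeated game on winning a few copies leaves most other copies in the situation of Corollary \ref{corollary: monopartite to bipartite}. We use the multivariate Golden--Thompson inequality of Sutter, Berta and Tomamichel \cite{SBT17}, in the following form. For self-adjoint matrices $H_0,\dots,H_N$,
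\begin{equation}
\Tr\exp\Big(\sum_{j=0}^N H_j\Big) \leq \sup_{\theta \in \bR} \big\| e^{(1+i\theta)H_0/2}e^{(1+i\theta)H_1/2} \cdots e^{(1+i\theta)H_N/2} \big\|_2^2, \label{equation: SBT}
\end{equation}
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The next lemma combines (\ref{equation: SBT}) with the semidefinite programming duality that underlies parallel repetition for a single quantum prover \cite{KW00}.

\begin{lemma}
\label{lemma: chain rule}
Let $\rho$ be a state on $RB$, and let $\Lambda$ be a channel from $B^{\otimes N}$ to $S$. Suppose that $\Psi$ is a state on $R_1 \cdots R_NS$ with $\Psi \leq e^t\Lambda(\rho^{\otimes N})$. Put $S_j=R_1 \cdots R_{j-1}S$, and let
\[ \ee_j=\min\big\{ \|\Psi_{R_jS_j}-\Lambda'(\rho)\|_1: \Lambda' \text{ is a channel from } B \text{ to } S_j \big\}. \]
Then $\sum_{j=1}^N \ee_j^2 \leq 4t$.
\end{lemma}

\begin{proof}
For each $j$, the states $\Lambda'(\rho)$ form a compact convex set. By the Hahn--Banach theorem, there is a self-adjoint contraction $T_j$ on $R_jS_j$ with
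\[ \Tr(T_j\Psi)=v_j+\ee_j, \quad \text{where } v_j=\max_{\Lambda'} \Tr(T_j\Lambda'(\rho)). \]
Set $H_j=\ee_jT_j/2$, so that $\|H_j\| \leq 1$. Since $e^x \leq 1+x+x^2$ on $[-1,1]$,
\begin{equation}
m_j:=\max_{\Lambda'} \Tr(e^{H_j}\Lambda'(\rho)) \leq \exp(\ee_jv_j/2+\ee_j^2/4). \label{equation: one step}
\end{equation}

Write $\rho=\sum_{a,b} \rho_{ab} \otimes E_{ab}$ with respect to matrix units of $B$. The map $\Gamma(E_{ab})=\rho_{ab}$ is completely positive. If $J(\Lambda')=\sum_{a,b} E_{ab} \otimes \Lambda'(E_{ab})$ is the Choi matrix, then $\Lambda'(\rho)=(\Gamma \otimes \mathrm{id})(J(\Lambda'))$. The Choi matrices of channels are exactly the positive $J$ with $\Tr_{S_j}J=I$. Let $\Gamma_j^*$ denote the adjoint of $\Gamma$ acting on the register $R_j$. By semidefinite programming duality (both programs are strictly feasible), there is an operator $Z_j \geq 0$ on the $j$-th copy of $B$ with
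\[ \Gamma_j^*(e^{H_j}) \leq Z_j \otimes I_{S_j} \quad \text{and} \quad \Tr Z_j=m_j. \]

Fix $\theta \in \bR$, and let $D_j=e^{(1+i\theta)H_1/2} \cdots e^{(1+i\theta)H_j/2}$, with $D_0=I$. The operator $D_{j-1}$ acts only on $S_j$. Hence,
\[ \Gamma_j^*(D_jD_j^*)=D_{j-1}\Gamma_j^*(e^{H_j})D_{j-1}^* \leq Z_j \otimes D_{j-1}D_{j-1}^*. \]
By complete positivity and induction, $\Gamma_1^* \cdots \Gamma_N^*(D_ND_N^*) \leq Z_1 \otimes \cdots \otimes Z_N \otimes I_S$. Let $\sigma=\Lambda(\rho^{\otimes N})$. Pairing the last inequality with $J(\Lambda)$ gives $\Tr(\sigma D_ND_N^*) \leq \prod_j m_j$.

For $u>0$, put $\sigma_u=\sigma+uI$. The logarithm is operator monotone, so $\Tr\Psi(\log\Psi-\log\sigma_u) \leq t$. The Gibbs variational principle and (\ref{equation: SBT}), with $H_0=\log\sigma_u$, now give
\[ \sum_{j=1}^N \Tr(H_j\Psi) \leq t+\log\Tr\exp\Big(\log\sigma_u+\sum_{j=1}^N H_j\Big) \leq t+\log\sup_{\theta}\Tr(\sigma_uD_ND_N^*). \]
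The norm of $D_N$ is bounded uniformly in $\theta$, so we may let $u \to 0$. By (\ref{equation: one step}), we conclude that
\[ \sum_j (\ee_jv_j/2+\ee_j^2/2) \leq t+\sum_j (\ee_jv_j/2+\ee_j^2/4), \]
which is the claim.
\end{proof}

The copies on which we condition are chosen by a standard argument (compare \cite{Rao11}).

\begin{lemma}
\label{lemma: conditioning}
Let $X_1,\dots,X_k$ be $\{0,1\}$-valued random variables with average $X$. Suppose that $0<2\gamma \leq \tau \leq 1$ and $\Pr(X \geq \tau)=e^{-L}$, and let $n \geq L/\gamma$ be a positive integer. Then there is a set $C$ of at most $n$ indices for which the event $\mathcal{W}_C=\{X_j=1 \text{ for all } j \in C\}$ satisfies
\[ \Pr(\mathcal{W}_C) \geq \gamma\tau^ne^{-L} \quad \text{and} \quad \bE(X \mid \mathcal{W}_C) \geq \tau-2\gamma. \]
\end{lemma}

\begin{proof}
Let $\mu_n=\bE X^n$. Then $\mu_n \geq \tau^ne^{-L}$, and Jensen's inequality gives $\mu_{n+1}/\mu_n \geq \mu_n^{1/n} \geq \tau-\gamma$. Let $C$ consist of $n$ independent uniform indices. The average over $C$ of $\bE(1_{\mathcal{W}_C}(X-\tau+2\gamma))$ is $\mu_{n+1}-(\tau-2\gamma)\mu_n \geq \gamma\mu_n$. Choose $C$ for which this expectation is at least $\gamma\mu_n$. Its positivity gives the second claim, and $X-\tau+2\gamma \leq 1$ gives the first.
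\end{proof}

\begin{theorem}
\label{theorem: repetition}
There is an absolute constant $c>0$ with the following property. Let $G$ be a quantum game of message length $\ell$, let $\omega(G)<\tau \leq 1$, and set $\beta=\sqrt{1-\omega(G)}-\sqrt{1-\tau}$. Then for every $k \geq 1$,
\[ \omega_k(G,\tau) \leq \exp\left(-\frac{(\beta/2)^{c/\beta}}{\ell^3}\, k\right). \]
\end{theorem}

\begin{proof}
Replacing $R$ by the support of $\eta_R$ and compressing $W$ changes no probabilities, so we may assume that $\dim R \leq \dim(AB)$. Fix a strategy for the repeated game, and let $\Omega$ be the joint vector after both players have applied their isometries. Let $X_j$ indicate a win in the $j$-th copy, and let $X$ be the average of the $X_j$. We may assume that $\Pr(X \geq \tau)=e^{-L}>0$. We must show that $L/k \geq \ell^{-3}(\beta/2)^{c/\beta}$.

Players in a single copy of $G$ can simulate the other copies using shared entanglement, so $\bE X \leq \omega(G)$. Since $\tau-\omega(G) \geq \beta^2$, Markov's inequality gives $e^{-L} \leq \omega(G)/\tau \leq 1-\beta^2$. Thus, $L \geq \beta^2$ and $\tau \geq \beta^2$. Set
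\[ \gamma=\beta^2/64 \quad \text{and} \quad n=\lceil L/\gamma \rceil \leq 2L/\gamma. \]
If $n>\gamma k$, then $L/k \geq \gamma^2/2$, which suffices. So assume that $n \leq \gamma k$. Choose $C$ as in Lemma \ref{lemma: conditioning}, let $p=\Pr(\mathcal{W}_C)$, and define the unit vector
\[ \Psi=p^{-1/2}\Big(\prod_{j \in C} W_j^{1/2}\Big)\Omega, \]
where $W_j$ is the copy of $W$ on $R_jA_j'B_j'$. Number the copies outside $C$ as $1,\dots,N$. For these copies, the conditional losing probabilities $q_j=\|(I-W_j)^{1/2}\Psi\|^2$ satisfy
\begin{equation}
\sum_{j=1}^N q_j \leq (1-\tau+2\gamma)k. \label{equation: losses}
\end{equation}

Let $\mathbf{R}=R_1 \cdots R_N$ and $T=\bigotimes_{j \in C} R_jA_j'B_j'$, so that $\log\dim T \leq n\ell$. Let $\mathbf{A}=A_1' \cdots A_N'E'$ and $\mathbf{B}=B_1' \cdots B_N'F'$ be the remaining registers of Alice and Bob. The conditioning is a contraction on $T$, so $\Psi_{\mathbf{RAB}} \leq p^{-1}\Omega_{\mathbf{RAB}}$. Every state $\rho$ on a space $YT$ satisfies $\rho \leq (\dim T)\rho_Y \otimes I_T$. It follows that
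\[ \Psi_{\mathbf{RB}} \leq e^t\,\Omega_{\mathbf{RB}} \quad \text{and} \quad \Psi_{\mathbf{RA}T} \leq e^t\,\Omega_{\mathbf{RA}} \otimes \frac{I_T}{\dim T}, \]
where
\[ t=\log(1/p)+2n\ell \leq n(2\log(1/\gamma)+1+2\ell) \leq 10L\ell/\gamma^2. \]
Bob's isometry does not affect $\Omega_{\mathbf{RA}}$. Hence, $\Omega_{\mathbf{RA}} \otimes I_T/\dim T$ is the image of $\eta_{RA}^{\otimes N}$ under a channel from $A^{\otimes N}$ to $\mathbf{A}T$. In the same way, $\Omega_{\mathbf{RB}}$ is the image of $\eta_{RB}^{\otimes N}$ under a channel from $B^{\otimes N}$ to $\mathbf{B}$.

Put $P_j=R_{j+1} \cdots R_N\mathbf{A}T$ and $Q_j=R_1 \cdots R_{j-1}\mathbf{B}$, so that $\Psi$ is a unit vector in $R_jP_jQ_j$. Apply Lemma \ref{lemma: chain rule} to Bob's side, and then to Alice's side with the copies in reverse order. We obtain channels $\Lambda_j$ from $A$ to $P_j$ and $\Lambda_j'$ from $B$ to $Q_j$ with
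\[ \sum_{j=1}^N \Big( \|\Psi_{R_jP_j}-\Lambda_j(\eta_{RA})\|_1^2+\|\Psi_{R_jQ_j}-\Lambda_j'(\eta_{RB})\|_1^2 \Big) \leq 8t. \]
Define $\ee>0$ by $\ee^2=8t/(\gamma k)$. At most $\gamma k$ of the summands exceed $\ee^2$, so at least $(1-2\gamma)k$ do not. By (\ref{equation: losses}), one of the latter indices $j$ has
\[ q_j \leq \frac{1-\tau+2\gamma}{1-2\gamma} \leq 1-\tau+8\gamma, \]
and therefore $\sqrt{q_j} \leq \sqrt{1-\tau}+\beta/2$.

Suppose that $\ee\ell \leq (\beta/8)^{4c_2/\beta}$. By Corollary \ref{corollary: monopartite to bipartite}, $\eta$ converts to $\Psi \in R_jP_jQ_j$ with error $\beta/4$. In a single copy of $G$, let the players perform this conversion and return the factors $A_j'$ of $P_j$ and $B_j'$ of $Q_j$. The square root of their losing probability is at most
\[ \sqrt{q_j}+\beta/4<\sqrt{1-\tau}+\beta=\sqrt{1-\omega(G)}, \]
which is a contradiction. We conclude that
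\[ (\beta/8)^{8c_2/\beta}<\ee^2\ell^2 \leq \frac{80L\ell^3}{\gamma^3k}. \]
Since $\gamma=\beta^2/64$ and $\beta \leq 1$, this gives the required bound for a suitable absolute constant $c$.
\end{proof}

One consequence is that a sublinear amount of communication cannot raise the fraction of copies that are won.

\begin{corollary}
\label{corollary: communication}
Suppose that, in the $k$-fold repetition of $G$, the players may exchange $b$ qubits in total, on a fixed schedule with any number of rounds. Then they win at least $\tau k$ copies with probability at most $4^b\omega_k(G,\tau)$. In particular, if $\tau>\omega(G)$, then doing so with probability $1/2$ requires $b=\Omega(k)$ as $k \to \infty$.
\end{corollary}

\begin{proof}
Teleport each qubit, but let the receiver omit the correction. This is a strategy without communication. With probability $4^{-b}$, all of the corrections are trivial, and conditioned on this event the final state is that of the original protocol. The last claim follows from Theorem \ref{theorem: repetition}.
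\end{proof}

\section{The modular spectrum and the dependence on the gap}
\label{section: gap}

In this last section, we construct a state in which one qubit has exponentially small conditional mutual information, but cannot be moved with an error below $1/(182m)$. The two relative modular spectra involved lie on interlacing grids.

Fix $m \geq 4$, and let $x_j=e^{j/(4m)}$ for $0 \leq j<4m$. On $A=\bC^{2m}$, let $J=\mathrm{diag}(x_0,x_2,\dots,x_{4m-2})$. Define $v=(v_0,\dots,v_{2m-1})$ by $v_j>0$ and
\[ v_j^2=-\frac{\prod_l (x_{2j}-x_{2l+1})}{\prod_{l \neq j} (x_{2j}-x_{2l})}, \]
where $0 \leq l<2m$. The right side is positive because the even and odd points interlace. By partial fractions,
\[ \frac{\det(z-J-vv^*)}{\det(z-J)}=1-\sum_j \frac{v_j^2}{z-x_{2j}}=\prod_l \frac{z-x_{2l+1}}{z-x_{2l}}. \]
Thus, $J'=J+vv^*$ has eigenvalues $x_1,x_3,\dots,x_{4m-1}$. Let $P$ be a projection of rank $m$ that annihilates $v,Jv,\dots,J^{m-1}v$. Set $Z=\Tr(J'+P)$, and note that $3m \leq Z \leq 7m$.

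Take $R=M=\bC^2$, and identify $AM$ with $A \oplus A$. Let $\eta \in RAMB$, with $\dim B \leq 4m$, be a purification of
\[ \eta_{RAM}=\frac{1}{Z}\big( E_{00} \otimes (J \oplus vv^*)+E_{11} \otimes (P \oplus 0) \big). \]
Tracing out $M$ gives $\eta_{RA}=Z^{-1}(E_{00} \otimes J'+E_{11} \otimes P)$.

\begin{lemma}
\label{lemma: small information}
The vector $\eta$ satisfies $I(R:M|A) \leq e^{-m/2}$.
\end{lemma}

\begin{proof}
For a function $f$ on $[1,4]$, define
\[ \mathcal{D}(f)=\Tr\big( f(J')+f(J+P)-f(J)-f(J'+P) \big). \]
All four matrices have spectrum in $[1,4]$. Writing out $H(RA)+H(AM)-H(RAM)-H(A)$ shows that $I(R:M|A)=\mathcal{D}(h)/Z$, where $h(x)=-x\log x$.

The number $-\mathcal{D}(x^r)$ is the sum of the traces of those words of length $r$ in $J$, $vv^*$ and $P$ that contain both $vv^*$ and $P$. Each such word has a subword $PJ^lvv^*$ or $vv^*J^lP$ with $l \leq r-2$. Hence, $\mathcal{D}$ vanishes on polynomials of degree at most $m$.

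For $x \in [1,4]$, write $x=\frac{5}{2}(1+y)$ with $|y| \leq \frac{3}{5}$. The series $(1+y)\log(1+y)=y+\sum_{r \geq 2} \frac{(-y)^r}{r(r-1)}$ shows that $h$ is uniformly within $\frac{3}{2m}(3/5)^m$ of a polynomial of degree $m$. The four matrices have $8m$ eigenvalues in total, so
\[ I(R:M|A) \leq \frac{12}{Z}\Big(\frac{3}{5}\Big)^m \leq e^{-m/2}. \qedhere \]
\end{proof}

\begin{proposition}
\label{proposition: obstruction}
If $M$ can be moved to Bob in $\eta$ with error $\beta$, then $\beta \geq 1/(182m)$.
\end{proposition}

\begin{proof}
Let $\theta=4\pi m$, so that $J^{i\theta}=I$ and $(J')^{i\theta}=-I$. For a state of the form $\alpha=E_{00} \otimes \alpha_0+E_{11} \otimes \alpha_1$, define
\[ \chi(\alpha)=\Tr\big(\alpha_0^{1/2+i\theta}\alpha_1^{1/2-i\theta}\big). \]
This is a Fourier coefficient of a spectral measure for the logarithm of the relative modular operator of $\alpha_0$ and $\alpha_1$. It is unchanged if $\alpha_0$ and $\alpha_1$ are tensored with a common state, or conjugated by a common isometry.

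Take $U,V,\psi,\psi'$ as in Definition \ref{definition: conversion}. The two vectors in that definition have marginals
\[ \alpha=U(\eta_{RAM} \otimes \psi_E)U^* \quad \text{and} \quad \alpha'=\eta_{RA} \otimes \psi'_{E'} \]
on $RAE'$. Since $J \geq I$ and $J' \geq I$,
\[ \chi(\alpha)=\frac{\Tr(J^{1/2}P)}{Z} \geq \frac{1}{7} \quad \text{and} \quad \chi(\alpha')=-\frac{\Tr((J')^{1/2}P)}{Z} \leq -\frac{1}{7}. \]

The Araki--Yamagami inequality \cite{AY81} states that $\||X|-|Y|\|_2 \leq \sqrt{2}\|X-Y\|_2$. Applied to the coefficient matrices of the two vectors, it gives $\|\alpha^{1/2}-(\alpha')^{1/2}\|_2 \leq \sqrt{2}\beta$. The functions $x \mapsto x^{1 \pm 2i\theta}$ on $[0,\infty)$ have Lipschitz constant $|1+2i\theta| \leq 26m$. They have the same Lipschitz constant on positive matrices in the Hilbert--Schmidt norm, as one sees by expanding in the two eigenbases. Therefore,
\[ \frac{2}{7} \leq |\chi(\alpha)-\chi(\alpha')| \leq 26m\sum_{r=0}^1 \|\alpha_r^{1/2}-(\alpha_r')^{1/2}\|_2 \leq 52m\beta. \qedhere \]
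\end{proof}

In particular, the hypothesis of Theorem \ref{theorem: transfer} cannot be weakened to $I(R:M|A) \leq e^{-o(1/\beta)}$. On many copies, however, the cost of moving $M$ is governed by the conditional mutual information. We use the state redistribution theorem of Devetak and Yard \cite{DY08,YD09}: if $Q>I(R:M|A)/(2\log 2)$, then with shared entanglement and at most $kQ$ qubits of communication, Alice can transfer $M^{\otimes k}$ to Bob in $\eta^{\otimes k}$, with fidelity tending to $1$ as $k \to \infty$.

\begin{theorem}
\label{theorem: counterexample}
For each $m \geq 4$, there is a quantum game $G_m$, all of whose messages have dimension at most $8m$, such that
\[ \omega(G_m) \leq 1-\frac{1}{(300m)^2} \quad \text{and} \quad \liminf_{k \to \infty} \omega_k(G_m,1)^{1/k} \geq \exp\big(-e^{-m/2}\big). \]
\end{theorem}

\begin{proof}
The referee prepares $\eta$, and sends $AM$ to Alice and $B$ to Bob. Alice must return $A$, Bob must return $MB$, and $W$ is the projection onto $\eta$. Suppose that a strategy wins with probability $1-\delta$. Then its final vector has inner product $\sqrt{1-\delta}$ with $\eta \otimes \psi'$ for some unit vector $\psi'$, so the strategy moves $M$ to Bob with error $\sqrt{2\delta}$. Proposition \ref{proposition: obstruction} gives $\delta \geq \frac{1}{2}(182m)^{-2} \geq (300m)^{-2}$.

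For the second claim, let $Q>I(R:M|A)/(2\log 2)$. By state redistribution, players who may send $kQ$ qubits win all $k$ copies with probability at least $1/2$, once $k$ is large. By Corollary \ref{corollary: communication}, $\omega_k(G_m,1) \geq \frac{1}{2}4^{-kQ}$. Letting $k \to \infty$ and then decreasing $Q$, we obtain
\[ \liminf_{k \to \infty} \omega_k(G_m,1)^{1/k} \geq e^{-I(R:M|A)}. \]
The result now follows from Lemma \ref{lemma: small information}.
\end{proof}

The games $G_m$ are rank-one quantum games in the sense of \cite{CJPP15}, and the referee keeps only one qubit. Thus, a rate polynomial in the gap already fails in that class.

\begin{thebibliography}{99}

\bibitem{AGZ10} G. W. Anderson, A. Guionnet and O. Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press, 2010.

\bibitem{AY81} H. Araki and S. Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. \textbf{81} (1981).

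\bibitem{BVY22} M. Bavarian, T. Vidick and H. Yuen, \emph{Anchored parallel repetition for nonlocal games}, SIAM J. Comput. \textbf{51} (2022).

\bibitem{Bu12} F. Buscemi, \emph{All entangled quantum states are nonlocal}, Phys. Rev. Lett. \textbf{108} (2012).

\bibitem{CWY15} K.-M. Chung, X. Wu and H. Yuen, \emph{Parallel repetition for entangled $k$-player games via fast quantum search}, Proc. CCC, 2015.

\bibitem{CSUU08} R. Cleve, W. Slofstra, F. Unger and S. Upadhyay, \emph{Perfect parallel repetition theorem for quantum XOR proof systems}, Comput. Complexity \textbf{17} (2008).

\bibitem{CJPP15} T. Cooney, M. Junge, C. Palazuelos and D. P\'erez-Garc\'ia, \emph{Rank-one quantum games}, Comput. Complexity \textbf{24} (2015).

\bibitem{vDH03} W. van Dam and P. Hayden, \emph{Universal entanglement transformations without communication}, Phys. Rev. A \textbf{67} (2003).

\bibitem{DY08} I. Devetak and J. Yard, \emph{Exact cost of redistributing multipartite quantum states}, Phys. Rev. Lett. \textbf{100} (2008).

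\bibitem{DSV15} I. Dinur, D. Steurer and T. Vidick, \emph{A parallel repetition theorem for entangled projection games}, Comput. Complexity \textbf{24} (2015).

\bibitem{FR15} O. Fawzi and R. Renner, \emph{Quantum conditional mutual information and approximate Markov chains}, Comm. Math. Phys. \textbf{340} (2015).

\bibitem{HM08} U. Haagerup and M. Musat, \emph{The Effros--Ruan conjecture for bilinear forms on $C^*$-algebras}, Invent. Math. \textbf{174} (2008).

\bibitem{Ha26} S. J. Harris, \emph{Self-testing for exact entanglement embezzlement}, arXiv:2605.22713 (2026).

\bibitem{Ho09} T. Holenstein, \emph{Parallel repetition: simplification and the no-signaling case}, Theory Comput. \textbf{5} (2009).

\bibitem{ILW08} B. Ibinson, N. Linden and A. Winter, \emph{Robustness of quantum Markov chains}, Comm. Math. Phys. \textbf{277} (2008).

\bibitem{JPY14} R. Jain, A. Pereszl\'enyi and P. Yao, \emph{A parallel repetition theorem for entangled two-player one-round games under product distributions}, Proc. CCC, 2014.

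\bibitem{KW00} A. Kitaev and J. Watrous, \emph{Parallelization, amplification, and exponential time simulation of quantum interactive proof systems}, Proc. STOC, 2000.

\bibitem{LTW13} D. Leung, B. Toner and J. Watrous, \emph{Coherent state exchange in multi-prover quantum interactive proof systems}, Chicago J. Theoret. Comput. Sci. (2013).

\bibitem{LKH23} T.-C. Lin, I. H. Kim and M.-H. Hsieh, \emph{A new operator extension of strong subadditivity of quantum entropy}, Lett. Math. Phys. \textbf{113} (2023).

\bibitem{OAI26} OpenAI, \emph{Threshold parallel repetition for finite-dimensional entangled games}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{PS02} G. Pisier and D. Shlyakhtenko, \emph{Grothendieck's theorem for operator spaces}, Invent. Math. \textbf{150} (2002).

\bibitem{Rao11} A. Rao, \emph{Parallel repetition in projection games and a concentration bound}, SIAM J. Comput. \textbf{40} (2011).

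\bibitem{Raz98} R. Raz, \emph{A parallel repetition theorem}, SIAM J. Comput. \textbf{27} (1998).

\bibitem{RV14} O. Regev and T. Vidick, \emph{Elementary proofs of Grothendieck theorems for completely bounded norms}, J. Operator Theory \textbf{71} (2014).

\bibitem{RV15} O. Regev and T. Vidick, \emph{Quantum XOR games}, ACM Trans. Comput. Theory \textbf{7} (2015).

\bibitem{SBT17} D. Sutter, M. Berta and M. Tomamichel, \emph{Multivariate trace inequalities}, Comm. Math. Phys. \textbf{352} (2017).

\bibitem{To15} D. Touchette, \emph{Quantum information complexity}, Proc. STOC, 2015.

\bibitem{Vo91} D. Voiculescu, \emph{Limit laws for random matrices and free products}, Invent. Math. \textbf{104} (1991).

\bibitem{Wa18} J. Watrous, \emph{The Theory of Quantum Information}, Cambridge University Press, 2018.

\bibitem{Wil15} M. M. Wilde, \emph{Recoverability in quantum information theory}, Proc. R. Soc. A \textbf{471} (2015).

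\bibitem{Wi16} A. Winter, \emph{Tight uniform continuity bounds for quantum entropies: conditional entropy, relative entropy distance and energy constraints}, Comm. Math. Phys. \textbf{347} (2016).

\bibitem{YD09} J. Yard and I. Devetak, \emph{Optimal quantum source coding with quantum side information at the encoder and decoder}, IEEE Trans. Inform. Theory \textbf{55} (2009).

\bibitem{Yu16} H. Yuen, \emph{A parallel repetition theorem for all entangled games}, Proc. ICALP, 2016.

\end{thebibliography}

\end{document}
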